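\documentclass{llncs}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newcommand{\In}{\mathit{in}}
\newcommand{\Out}{\mathit{out}}
\newcommand{\Sk}{\mathrm{Sketch}}
\newcommand{\co}[1]{\overline{#1}}
\algdef{SE}{Step}{EndStep}[1]{\textproc{#1}}{}
\algtext*{EndStep}

\title{Min-cuts and Shortest Cycles in Planar Graphs in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
We show that a shortest cycle and a minimum cut of an undirected planar graph with nonnegative weights can be found deterministically in $O(n)$ time.
This strengthens the $O(n\log\log n)$ bound of Łącki and Sankowski and gives it a short elementary proof.
The algorithm combines star contractions with Dijkstra's algorithm, and uses no separator theorem, dense distance graphs or flows.
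\end{abstract}

\section{Introduction}
We consider two problems on an undirected planar graph with nonnegative edge weights.
A \emph{minimum cut} is a lightest set of edges whose removal disconnects the graph.
A \emph{shortest cycle} is a lightest simple cycle, and its weight is called the \emph{girth}.
Planar duality turns the first problem into the second, so our algorithm deals with cycles only.

For general graphs, near-linear time minimum cut algorithms were given by Karger~\cite{karger}, using randomization, and by Henzinger \emph{et al.}~\cite{hlrw}, without it.
A recent preprint of Gholami and Hajiaghayi~\cite{gh} reports a Monte Carlo algorithm running in $O((m+n)2^{O(\log^* n)})$ time.

For unweighted planar graphs, Weimann and Yuster~\cite{wy} computed the girth in $O(n\log n)$ time, and Chang and Lu~\cite{cl} in $O(n)$ time.
For weighted planar graphs, Chalermsook \emph{et al.}~\cite{cfn} obtained $O(n\log^2 n)$ time.
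Italiano \emph{et al.}~\cite{insw} lowered this to $O(n\log n\log\log n)$, and Łącki and Sankowski~\cite{ls} to $O(n\log\log n)$, the best deterministic bound known to us.
The proof in~\cite{ls} relies on $r$-divisions with few holes and the flow algorithm of~\cite{insw}, and on three specialized shortest path algorithms~\cite{fr,hkrs,klein}.
It also has to cut dense distance graphs along cycles that may wind around holes.
Mozes \emph{et al.}~\cite{mnnw} extended the bound to directed graphs, again by means of dense distance graphs.
We need none of these tools, and we obtain a better bound.

\begin{theorem}\label{thm:main}
A shortest cycle and a minimum cut of an $n$-vertex undirected planar graph with nonnegative real edge weights can be found deterministically in $O(n)$ time.
Weights are only added and compared.
\end{theorem}

The proof rests on two observations. Let $g$ be the girth.
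First, in a piece of the graph with $k$ boundary vertices, all paths shorter than $g/2$ between boundary vertices fit into a \emph{sketch} of size $O(k)$, which one run of Dijkstra's algorithm finds.
Second, if the graph is split into pieces, at most one of them holds more than half of the length of a shortest cycle.
By following this piece down a decomposition tree, we reach a node where the whole cycle lies in three sketches, or in one sketch and one piece of constant size.

Several ingredients come from earlier work.
The sketch is a variant of the Voronoi construction in Mehlhorn's Steiner tree algorithm~\cite{mehlhorn}.
Closing a cycle with two short paths is the basic step of girth algorithms since Itai and Rodeh~\cite{ir}.
Our decomposition adapts the heavy star contraction of Czygrinow \emph{et al.}~\cite{chw}.
Replacing a piece by a certificate as small as its boundary is the idea of separator based sparsification~\cite{egis}.
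Summaries of both the inside and the outside of each piece are used in~\cite{bsw}, and super edges in~\cite{ls}.
What we believe to be new is that Mehlhorn's construction keeps short paths exactly (Lemma~\ref{lem:sketch}), and that short paths are all one needs (Lemma~\ref{lem:local}).
We do not treat the dynamic problem that is also studied in~\cite{ls}.

Section~\ref{sec:prelim} fixes the notation, Section~\ref{sec:sketch} constructs the sketches, and Section~\ref{sec:alg} proves Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}
We refer to weights as lengths, and write $w(H)$ for the total length and $g(H)$ for the girth of a graph $H$.
A forest has girth $\infty$.
Paths and cycles are simple.
The input graph is simple and so has $O(n)$ edges.
Graphs derived from it may have loops and pairs of parallel edges, which count as cycles.
Note that a closed walk that uses some edge exactly once contains a cycle, and this cycle is no longer than the walk.

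We use only the following classical facts about planar graphs.
Deleting, contracting and subdividing edges preserves planarity.
By Euler's formula, a simple planar graph on $k\ge1$ vertices has at most $3k$ edges and a vertex of degree at most~$5$.
An embedding can be found in linear time~\cite{ht}.
The inclusion-minimal cuts of a connected plane graph are exactly the cycles of its dual~\cite{whitney}.

Since weights are nonnegative, some minimum cut is inclusion-minimal.
A disconnected graph has an empty cut.
Hence it suffices to find a shortest cycle in a plane multigraph with $O(n)$ edges.

\paragraph{Simplifying Assumptions}
We record the shortest loop as a candidate and delete all loops.
Then we replace each vertex of degree $d>3$ by a path of $d$ vertices with edges of length zero, and attach the old edges to these vertices in the order of the embedding.
Each old cycle extends to a new cycle of the same length.
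Each new cycle uses an old edge, so it contracts to a closed walk that uses this edge once.
Thus the girth is unchanged, and a shortest cycle can be translated back in linear time.

Connected components are handled separately.
From now on $G=(V,E)$ is a connected loopless planar graph with maximum degree at most $3$ and $m\ge1$ edges, and our goal is $O(m)$ time.

\paragraph{Pieces}
Let $G'$ be obtained from $G$ by subdividing each edge with a \emph{midpoint}.
One half of the edge gets its whole length and the other gets length zero.
For $X\subseteq V$, the \emph{piece} $P(X)$ consists of the edges of $G'$ incident to $X$.
Its \emph{boundary} $\partial X$ is the set of midpoints of the edges of $G$ with exactly one end in $X$.
These are the only vertices of $G'$ that have incident edges both in $P(X)$ and outside it.
We write $\co X=V\setminus X$, and note that $\partial\co X=\partial X$.
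For disjoint $X$ and $Y$, the piece $P(X\cup Y)$ is the edge-disjoint union of $P(X)$ and $P(Y)$, and $\partial(X\cup Y)$ is the symmetric difference of $\partial X$ and $\partial Y$.

\paragraph{Compressed Subgraphs}
A \emph{compressed subgraph} of $P(X)$ is a subgraph $H$ whose edges are partitioned into paths, called \emph{super edges}, such that each inner vertex of a super edge has degree $2$ in $H$ and is not in $\partial X$.
We denote the number of super edges by $|H|$.
The piece itself is a compressed subgraph, with single edges as super edges.

We store each super edge as one edge of the same length.
Since $H$ is a subdivision of the stored graph, the two have the same cycles and the same paths between vertices of $\partial X$.
The stored graph is loopless and planar, and has maximum degree at most~$3$.

If $X$ and $Y$ are disjoint, the union of compressed subgraphs of $P(X)$ and $P(Y)$ is a compressed subgraph of $P(X\cup Y)$.
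This is because an inner vertex of a super edge has no incident edges outside its own piece.
With a scratch array indexed by the vertices of $G'$, such unions, as well as symmetric differences of boundaries, are formed in time linear in the sizes of the operands.

\section{Sketches for Short Paths}\label{sec:sketch}
Let $H$ be a compressed subgraph of $P(X)$.
In this section we work on its stored graph, so an edge means a super edge of $H$.

We run Dijkstra's algorithm once, with all vertices of $\partial X$ that occur in $H$ as sources, and discard the vertices it does not reach.
This gives a shortest paths forest $F$ in which each source is the root of its own tree.
Let $\rho(v)$ be the root of the tree containing $v$.
The tree path from $v$ to $\rho(v)$ is the \emph{root path} of $v$.
Its length $d(v)$ is the distance in $H$ from $v$ to $\partial X$.

A \emph{link} is an edge $e=uv$ outside $F$.
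Its \emph{type} is the unordered pair $\{\rho(u),\rho(v)\}$, where the two roots may coincide.
The link and the root paths of $u$ and $v$ form a walk $W_e$ between $\rho(u)$ and $\rho(v)$, of length
\[
\ell(e)=d(u)+w(e)+d(v).
\]
For each type we \emph{keep} the two links with the smallest $\ell$, breaking ties arbitrarily, or the only link if there is just one.
We define $\Sk(H,\partial X)$ as the union of the walks $W_e$ over all kept links.

\begin{lemma}\label{lem:sketch}
Let $H'=\Sk(H,\partial X)$, $k=|\partial X|$ and $h=|H|+k+2$.
\begin{enumerate}
\item[(a)] In $O(h\log h)$ time we can compute $H'$ as a compressed subgraph of $P(X)$ with $|H'|\le 40k$.
\item[(b)] $H'$ contains every path $Q$ of $H$ that joins two vertices of $\partial X$ and satisfies $2w(Q)<g(H')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Contracting the trees of $F$ gives a planar graph on at most $k$ vertices.
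So there are at most $3k$ types with distinct roots and at most $k$ with equal roots, and at most $8k$ links are kept.
Mark their ends, and let $F'$ be the union of the root paths of the at most $16k$ marked vertices.
Every leaf of $F'$ is marked, so at most $16k$ vertices are \emph{branching}, that is, have two or more children in $F'$.

Cut $F'$ into paths at the roots and at the marked and branching vertices.
Each of these paths is determined by its lower end, which is marked or branching, so there are at most $32k$ of them.
Their inner vertices have degree $2$ in $H'$ and are not in $\partial X$.
We take these paths and the kept links as the super edges of $H'$.
The time is dominated by Dijkstra's algorithm and by sorting the links.

(b) Let $e=uv$ be a link on $Q$.
The two parts of $Q-e$ lead from $u$ and from $v$ to $\partial X$, so $\ell(e)\le w(Q)$.
Suppose that $e$ is not kept.
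Then two other links $e_1,e_2$ of the same type are kept, and $\ell(e_1),\ell(e_2)\le\ell(e)$.
The walks $W_{e_1}$ and $W_{e_2}$ have the same ends, so they form a closed walk in $H'$ that uses $e_1$ exactly once.
This gives $g(H')\le\ell(e_1)+\ell(e_2)\le 2w(Q)$, a contradiction.

Hence all links on $Q$ are kept.
Removing them splits $Q$ into paths of $F$ whose ends are roots or marked vertices.
A path in a rooted tree lies in the union of the root paths of its ends, so all these paths lie in $H'$.\qed
\end{proof}

\section{An $O(n)$ Time Algorithm}\label{sec:alg}
A \emph{decomposition tree} is a rooted binary tree whose nodes are nonempty subsets of $V$.
Its root is $V$, and each inner node $X$ is the disjoint union of its two children, which we always call $X_1$ and $X_2$.
We store the boundaries of all nodes, but the vertex sets of the leaves only.
For an inner node we put
\[
b(X)=|\partial X_1|+|\partial X_2|.
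\]
Then $|\partial X|\le b(X)$, and $b(X)\ge2$ because $G$ is connected.

Algorithm~\ref{alg:main} builds such a tree, sketches the inside and the outside of every node, and searches one small \emph{local graph} $L(X)$ per node.
We analyze its steps in turn.

\begin{algorithm}[t]
\begin{algorithmic}[1]
\Procedure{ShortestCycle}{$G$}
\Step{Divide:}
\State build the decomposition tree of Lemma~\ref{lem:tree}
\EndStep
\Step{Reduce:}
\For{each leaf $X$}
\State $\In(X)\gets\Sk(P(X),\partial X)$
\EndFor
\For{each inner node $X$, bottom-up}
\State $\In(X)\gets\Sk(\In(X_1)\cup\In(X_2),\partial X)$
\EndFor
\State $\Out(V)\gets$ the empty graph
\For{each inner node $X$, top-down}
\State $\Out(X_1)\gets\Sk(\Out(X)\cup\In(X_2),\partial X_1)$
\State $\Out(X_2)\gets\Sk(\Out(X)\cup\In(X_1),\partial X_2)$
\EndFor
\EndStep
\Step{Conquer:}
\For{each inner node $X$}
\State recurse on the components of $L(X)=\In(X_1)\cup\In(X_2)\cup\Out(X)$
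\EndFor
\For{each leaf $X$}
\State search $L(X)=P(X)\cup\Out(X)$ by brute force
\EndFor
\State \Return the shortest of the cycles found, if any
\EndStep
\EndProcedure
\end{algorithmic}
\caption{Shortest cycle in a connected loopless planar graph of maximum degree at most $3$}
\label{alg:main}
\end{algorithm}

\subsection{Dividing Step}
We build the tree from the bottom by merging clusters of vertices in rounds.
Each round removes a constant fraction of the edges between clusters, while the largest boundary grows by at most a constant factor.

\begin{lemma}\label{lem:tree}
There is an absolute constant $r$ such that in $O(m)$ time we can build a decomposition tree whose leaves have at most $r$ vertices each, and whose inner nodes satisfy
\[
\sum_X b(X)\le \frac{m}{160}
\qquad\text{and}\qquad
\sum_X b(X)\log b(X)=O(m).
\]
\end{lemma}

\begin{proof}
We maintain a partition of $V$ into \emph{clusters} that induce connected subgraphs of $G$.
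We start with single vertices and stop when one cluster is left.
Let $K$ be the simple graph obtained by contracting the clusters; it is planar and connected.
Give each edge $YZ$ of $K$ the weight $\mu(YZ)$, equal to the number of edges of $G$ between $Y$ and $Z$.
Let $M$ be the total weight, so that $\sum_Y|\partial Y|=2M$.
A round has three steps.
\begin{enumerate}
\item Delete the vertices of $K$ one by one, always choosing one of current degree at most $5$.
When $Y$ is deleted, select its heaviest remaining edge, if it has one, and make the other end the parent of $Y$.
Parents are deleted after their children, so the selected edges form a rooted forest.
Its weight is at least $M/5$.
\item Drop the edge from $Y$ to its parent whenever its weight is less than $|\partial Y|/20$.
This loses at most $2M/20$, so the remaining forest has weight at least $M/10$.
\item Split the edges of the remaining forest into two classes, by the parity of the depth of the child.
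Each class is a set of vertex-disjoint stars with parents as centers.
Take the heavier class, which has weight at least $M/20$, and merge each of its stars into one cluster.
\end{enumerate}
Thus $M\le0.95^{\,i-1}m$ at the start of round $i$.
The graph $K$ has at most $M+1$ vertices, and is built by bucket sorting the list of the $M$ edges between clusters.
So a round takes $O(M)$ time, and all rounds take $O(m)$ time.

Consider a star with center $Z$.
By step 2, the boundary sizes of its clusters add up to at most $|\partial Z|+20\sum_Y\mu(YZ)\le21|\partial Z|$.
This also bounds the boundary size of the merged cluster.
Initially all boundaries have size at most $3$.
By induction, the sum for a star of round $i$ is at most $3\cdot21^i\le2^{6i}$.
Since $G$ is connected, each cluster of the star has a nonempty boundary, so the star has at most $2^{6i}$ clusters.
We record the merge as a balanced binary tree over these clusters, of height at most $6i$.
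Together these trees form a decomposition tree.

For a node $X$ created in round $i$, the number $b(X)$ is at most the sum of $|\partial Y|$ over the clusters $Y\subseteq X$ of its star.
Each such cluster lies below at most $6i$ nodes created in this round.
Therefore
\begin{equation}\label{eq:round}
\log_2 b(X)\le 6i
\qquad\text{and}\qquad
\sum_{X\text{ created in round }i} b(X)\le 12\,i\cdot0.95^{\,i-1}m .
\end{equation}
The series $\sum_i i^2\,0.95^{\,i}$ converges, so $\sum_X b(X)\log b(X)=O(m)$.
This also pays for the boundaries, as $\partial X$ is computed from $\partial X_1$ and $\partial X_2$ in $O(b(X))$ time.

Finally, fix a constant $i_0$ with $\sum_{i>i_0}12\,i\cdot0.95^{\,i-1}\le1/160$.
Prune the tree so that its leaves are the clusters present after round $i_0$, or just $V$ if the process stops earlier.
The remaining inner nodes were created after round $i_0$, so they satisfy $\sum_X b(X)\le m/160$.
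Each leaf has at most $r=\prod_{i\le i_0}2^{6i}$ vertices.\qed
\end{proof}

\subsection{Reducing Step}
The set $X$ is the disjoint union of $X_1$ and $X_2$.
Likewise, $\co{X_1}$ is the disjoint union of $\co X$ and $X_2$, and symmetrically for $\co{X_2}$.
By induction, every call of $\Sk$ in Algorithm~\ref{alg:main} therefore has a valid input.
The graph $\In(X)$ is a compressed subgraph of $P(X)$, and $\Out(X)$ is a compressed subgraph of $P(\co X)$.
In particular, every local graph is a compressed subgraph of $P(V)=G'$.

By Lemma~\ref{lem:sketch}(a), both $\In(X)$ and $\Out(X)$ have at most $40|\partial X|$ super edges.
So for an inner node
\[
|L(X)|\le40\bigl(|\partial X_1|+|\partial X_2|+|\partial X|\bigr)\le80\,b(X).
\]
The three calls made at an inner node $X$ work on parts of $L(X)$, and take $O(b(X)\log b(X))$ time.
The call made at a leaf takes constant time, and there are at most $m+1$ leaves.
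Lemma~\ref{lem:tree} now gives the following.

\begin{corollary}\label{cor:size}
All local graphs are computed in $O(m)$ time.
The local graphs of the inner nodes have at most $m/2$ super edges in total.
\end{corollary}

\subsection{Conquering Step}
The next lemma shows that the algorithm may restrict its search to the local graphs.

\begin{lemma}\label{lem:local}
$g(G)=\min_X g(L(X))$, where $X$ ranges over all nodes of the tree.
\end{lemma}

\begin{proof}
Local graphs are subgraphs of $G'$, so none has girth below $g=g(G)$.
This settles the case $g=\infty$.
Otherwise let $C$ be a shortest cycle of $G'$, and suppose that every local graph has girth greater than $g$.
Then so do all sketches, because $\In(X)$ and $\Out(X)$ are subgraphs of $L(X)$.

For $Y\subseteq V$, let $C_Y$ consist of the edges of $C$ in $P(Y)$.
Call $Y$ \emph{light} if $C_Y\ne C$ and $2w(C_Y)\le g$.
The empty set is light, and so is every subset of a light set.
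Moreover, at least one of $Y$ and $\co Y$ is light: take the one whose piece has no edge of $C$ if there is such a set, and otherwise the one holding the shorter part of $C$.

If $Y$ is light, then $C_Y$ is a union of paths $Q$ that have both ends in $\partial Y$ and satisfy $2w(Q)\le g$.
By Lemma~\ref{lem:sketch}(b), a sketch that the algorithm computes for $P(Y)$ then contains $C_Y$, provided its input does.
That input is either $P(Y)$ itself, or the union of sketches for two sets that partition $Y$ and are therefore light too.
Induction in the order of computation gives, for every node $X$,
\[
X\text{ light}\ \Longrightarrow\ C_X\subseteq\In(X),
\qquad
\co X\text{ light}\ \Longrightarrow\ C_{\co X}\subseteq\Out(X).
\]

Take a deepest node $X$ whose complement is light; the root shows that one exists.
If $X$ is a leaf, then $C\subseteq P(X)\cup\Out(X)$.
If $X$ is an inner node, then $\co{X_1}$ and $\co{X_2}$ are not light.
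So $X_1$ and $X_2$ are light, and $C\subseteq\In(X_1)\cup\In(X_2)\cup\Out(X)$.
In both cases $C$ lies in $L(X)$, a contradiction.\qed
\end{proof}

\subsection{Terminal Step}
For a leaf $X$, the piece $P(X)$ has at most $3r$ edges and $|\partial X|\le3r$.
Hence $|L(X)|\le123r$, and brute force finds a shortest cycle of $L(X)$ in constant time.
We can now put the steps together.

\begin{proof}[of Theorem~\ref{thm:main}]
The recursive calls are made on the components of the stored local graphs.
These are again connected, loopless and planar, with maximum degree at most $3$.
By Corollary~\ref{cor:size}, their numbers of edges $m_1,m_2,\ldots$ add up to at most $m/2$.
So the recursion terminates, and by Lemma~\ref{lem:local} and induction on $m$ it finds a shortest cycle whenever $G$ has a cycle.

To report this cycle in $G$, we store with each super edge the list of super edges from which it was formed.
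These lists have total size $O(m)$, since they are written in $O(m)$ time.
We expand only the best cycle.
It repeats no edge, so each list is read at most once.

The work outside the recursive calls is therefore at most $cm$ for an absolute constant $c$, and the running time satisfies
\[
T(m)\le cm+\sum_j T(m_j),\qquad \sum_j m_j\le \frac m2 .
\]
By induction, $T(m)\le2cm$.
The reductions of Section~\ref{sec:prelim} now give a shortest cycle and a minimum cut of the input graph in $O(n)$ time.\qed
\end{proof}

The constant $r$ given by our proof is enormous.
Its only purpose is to let the algorithm call itself, so that no other shortest cycle algorithm is needed.
One may instead keep single vertices as leaves and apply the $O(n\log^2n)$ algorithm of~\cite{cfn} to every local graph.
By~\eqref{eq:round} the total time is still linear, because $\sum_i i^3\,0.95^{\,i}$ converges.

\end{document}
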